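\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathrm J}
\newcommand{\Rho}{\mathrm P}
\newcommand{\Pop}{\mathsf P}
\newcommand{\II}{\mathrm{II}}
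\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Exact higher Willmore energies]{Exact higher Willmore energies and the decomposition of integrated conformal hypersurface invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension we find a pointwise conformal hypersurface invariant whose integral has gradient exactly equal to the singular Yamabe obstruction density. More generally, we prove that a natural scalar of a hypersurface with conformally invariant integral is the sum of a pointwise conformal invariant, a divergence and a multiple of the Pfaffian. This is the codimension one case of the conjectured extrinsic version of Alexakis' theorem. We also settle the relation between the obstruction density and the energy $\int N^A\Pop_nN_A$ of Gover and Waldron. Its gradient has the same leading term as the obstruction density, up to an explicit nonzero constant, in odd as well as even dimensions. The two are proportional only for hypersurfaces of dimension two and three.
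\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a Riemannian manifold of dimension $n+1\geq3$, and let $\Sigma$ be a closed embedded hypersurface with a chosen unit normal. A \emph{natural scalar} of $\Sigma$ is a universal linear combination of complete contractions of the unit normal, the ambient curvature, the second fundamental form $\II$, and covariant derivatives of the last two. The volume form is not allowed as a factor. A natural scalar has \emph{weight} $-n$ if it is multiplied by $\Omega^{-n}$ when $g$ is replaced by $\Omega^2g$ for a constant $\Omega>0$. It is a \emph{pointwise conformal invariant} if the same holds for every positive function $\Omega$.

The Willmore energy of a surface has two properties that one would like to keep in higher dimensions. It is the integral of a pointwise conformal invariant, and its gradient is the obstruction to smoothness in the singular Yamabe problem. In general dimension the known constructions guarantee one property or the other. Our aim is to obtain both.

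\subsection{The singular Yamabe problem and higher Willmore energies}

Put $\J^g=\Sc^g/2n$. By \cite{ACF,GW15} there is a smooth defining density $\sigma$ for $\Sigma$, of weight one and increasing along the chosen normal, such that
\begin{equation}\label{unit}
I^2:=|d\sigma|_g^2-\tfrac2{n+1}\,\sigma(\Delta^g+\J^g)\sigma=1+\sigma^{n+1}B
\end{equation}
with $B$ smooth. It is unique modulo $O(\sigma^{n+2})$. The singular metric $g^o=\sigma^{-2}g$ has scalar curvature $-n(n+1)I^2$. The restriction $\cB=B|_\Sigma$ is the \emph{obstruction density}.

We define gradients by $\delta\cF=\int_\Sigma f\grad\cF$, where $f$ is the speed of $\Sigma$ along the chosen normal. Let $\cA$ be the coefficient of $\log(1/\eps)$ in the $g^o$-volume of $\{\eps<\sigma<\eps_0\}$. Graham \cite{Gra} and Gover--Waldron \cite{GWvol} showed that this \emph{anomaly} is the conformally invariant integral of a natural scalar of weight $-n$, and that
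\begin{equation}\label{gradA}
\grad\cA=\tfrac12(n^2-1)\,\cB .
\end{equation}
Their integrands are not pointwise invariant. In \cite{GW}, Gover and Waldron introduced the energy
\[
\cW=\int_\Sigma N^A\Pop_nN_A ,
\]
where $N$ is the normal tractor and $\Pop_n$ is the critical extrinsic conformal Laplacian power. This integrand is pointwise invariant. Their main result \cite[Theorem 1.5]{GW} is that $\grad\cW$ and $\cB$ have proportional linear leading terms when $n$ is even. Exact proportionality holds for $n=2$ \cite{GW} and $n=3$ \cite{GGHW}. In \cite[Section 6]{GW} it is suggested that the leading terms agree for all odd $n$ too. This leaves the following problem.

\begin{problem}\label{prob}
For every $n$, find a pointwise conformal invariant whose integral has gradient $\cB$. Decide whether a multiple of $N^A\Pop_nN_A$ is such an invariant.
\end{problem}

As far as we know, the first part had been solved only for $n\leq4$. The case $n=4$ follows from the explicit computations of Blitz, Gover and Waldron \cite{BGW} and Juhl \cite{Juhl}. Other manifestly invariant energies, with the right linear leading term in even dimensions, are given in \cite{AG}. We solve the first part in general.

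\begin{theorem}\label{exact}
For every $n\geq2$ there are a pointwise conformal invariant $\cI_n$ of weight $-n$ and a constant $c_n$, zero for odd $n$, such that
\[
\cA=c_n\,\chi(\Sigma)+\int_\Sigma\cI_n
\]
for all $(M,g,\Sigma)$. In particular $\grad\int_\Sigma\cI_n=\frac12(n^2-1)\cB$ exactly, in every background.
\end{theorem}

Section~\ref{holo} gives explicit solutions of Problem~\ref{prob} when $n$ is odd, and for all $n$ when $M$ is conformally flat. Theorem~\ref{exact} is a special case of the following structure theorem.

\begin{theorem}\label{decomp}
Let $n\geq2$, and let $F$ be a natural scalar of weight $-n$ whose integral is conformally invariant for all $(M,g,\Sigma)$. Then
\[
F=c\,\Pf(\bar g)+\cI+\bar\nabla_aT^a .
\]
Here $\bar g$ is the induced metric, $\Pf$ is its Pfaffian, $\cI$ is a pointwise conformal invariant, and $T$ is a natural tangent vector field. The first term is absent for odd $n$.
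\end{theorem}

The intrinsic version of this statement is the Deser--Schwimmer conjecture, proved by Alexakis \cite{Alex}. We use his theorem when $n$ is even. For hypersurfaces, Mondino and Nguyen \cite{MN} treated integrands that involve no derivatives of curvature, under a further structural hypothesis. Juhl \cite{Juhl} decomposed the extrinsic $Q$-curvature for $n=4$ and conjectured such a decomposition of it in general dimension; Theorem~\ref{decomp} provides one. The general submanifold statement is recorded as a conjecture in \cite{CKLTY}. We do not address higher codimension.

Next we answer the second part of Problem~\ref{prob}. Set
\[
(\lambda_n,p)=
\begin{cases}
\big(n(n+1),\,1\big),& n\text{ even},\\[1mm]
\big(\tfrac32(n^2-1),\,2\big),& n\text{ odd}.
\end{cases}
\]

\begin{theorem}\label{compare}
Let $n\geq2$.
\begin{enumerate}
\item[(i)] On the graph of $\eps u$ in $\R^{n+1}$ we have $\cB=\eps^p\,\cB^{(p)}(u)+O(\eps^{p+1})$, where $\cB^{(p)}$ is the nonzero operator \eqref{Beven} or \eqref{Bodd}. Moreover
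\[
\grad\cW=-(n-1)!^2\,\lambda_n\,\cB+O(\eps^{p+1}).
\]
\item[(ii)] If $n\geq4$, there is no constant $\lambda$ such that $\grad\cW=\lambda\cB$ for all hypersurfaces of $\R^{n+1}$.
\end{enumerate}
\end{theorem}

So the suggestion of \cite{GW} for odd $n$ is correct, while exact agreement holds precisely when $n=2,3$. The positivity of the anomaly is also left open in \cite{GW}. Proposition~\ref{unbounded} shows that it is unbounded in both directions for every $n\geq3$.

\subsection{Structure of the article}

Section~\ref{res} expresses $\cA$ and $\cW$ as residues and computes variations. In Section~\ref{dec} we deform $g^o$ canonically to an approximate Poincar\'e--Einstein metric. This is the key step for Theorems~\ref{exact} and~\ref{decomp}. Sections~\ref{lead} and~\ref{beyond} prove the two parts of Theorem~\ref{compare}. One tractor computation is deferred to the appendix.

\subsection{Notation}

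Bars mark objects intrinsic to $\Sigma$. Undecorated $\nabla$, $\Delta=\nabla^a\nabla_a$, norms and traces refer to $g^o$, coupled to the tractor connection where needed. ``Smooth'' means smooth across $\Sigma$. A covariant tensor $t$ of rank $j$ is $O_k$ if $\sigma^{j-k}t$ is smooth. This property is preserved by $\nabla$ and by contractions. For functions and tractors, $O(\sigma^k)$ means $\sigma^k$ times a smooth section.

\section{A residue calculus for conformal hypersurfaces}\label{res}

\subsection{Residues}

Call a field \emph{polar} if it becomes smooth after multiplication by a power of $\sigma$. For a polar function $h$, let $\Res h$ be the coefficient of $\log(1/\eps)$ in $\int_{\eps<\sigma<\eps_0}h\,dv^{g^o}$. Thus $\cA=\Res1$. This is a version of the calculus of \cite{GWvol,JO}.

\begin{lemma}\label{reslem}
The residue is unchanged if the cutoff uses another defining function. Moreover:
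\begin{enumerate}
\item[(i)] $\Res(\dv\xi)=0$ for every polar vector field $\xi$.
\item[(ii)] $\Res(\sigma^nT)=\int_\Sigma T$ for smooth $T$ of weight $-n$. In particular $\Res h=0$ if $h=O(\sigma^{n+1})$.
\item[(iii)] Let $\Sigma_t$, $\sigma_t$ vary smoothly, and let $h_t$ be a smooth family divided by a power of $\sigma_t$. With $\omega=-\dot\sigma/\sigma$,
\[
\tfrac d{dt}\Res h_t=\Res\big(\dot h+(n+1)\omega h\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A change of cutoff contributes a term with a Laurent expansion in $\eps$ and no logarithm. So does the boundary term in the divergence theorem, which gives (i). Part (ii) holds because $|d\sigma|_g=1$ along $\Sigma$.

For (iii), pull back by diffeomorphisms taking $\sigma_t$ to $\sigma_0$. The residue can then be differentiated termwise. The derivative of the pulled back density differs from $\partial_t(h_t\,dv^{g^o_t})$ by a Lie derivative, and this has no residue by (i).
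\end{proof}

Iterating (iii) shows that $\Res$ commutes with Taylor expansion of the density $h_t\,dv^{g^o_t}$ in $t$.

\subsection{The Laplace--Robin operator}

We recall the following from \cite{BEG,GW}. In the scale $g^o$ a standard tractor is a triple $(a,\mu,b)$ of squared length $2ab+|\mu|^2$, and
\begin{equation}\label{conn}
\nabla(a,\mu,b)=(\nabla a-\mu,\ \nabla\mu+b\,g^o+a\Rho,\ \nabla b-\Rho\mu),
\end{equation}
where $\Rho$ is the Schouten tensor of $g^o$. A triple with components $O_k$ is an $O(\sigma^{k-1})$ tractor. If $X=(0,0,1)$, then $\sigma X$ is smooth and null. The scale tractor $I=(1,0,\frac12I^2)$ is a smooth extension of $N$.

On densities or tractors of weight $w$, the Laplace--Robin operator is
\begin{equation}\label{ID}
I\cdot D=(n+2w-1)\Big(\nabla_{\grad^g\sigma}-\tfrac w{n+1}\big[(\Delta^g+\J^g)\sigma\big]\Big)-\sigma(\Delta^g+w\J^g).
\end{equation}
It is conformally invariant and lowers the weight by one. Put $y=-I^{-2}I\cdot D$. On weight zero, $y^n$ is tangential, and its restriction to $\Sigma$ is $\Pop_n$.

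Evaluating \eqref{ID} in the scale $g^o$, where $\J=-\frac{n+1}2I^2$, gives for smooth $T$ of weight $-k$
\begin{equation}\label{yform}
\sigma^{k+1}\,yT=\big(I^{-2}\Delta+k(n-k)\big)(\sigma^kT).
\end{equation}
In particular $\Delta(\sigma^kT)=-k(n-k)\sigma^kT+O(\sigma^{k+1})$. We draw three consequences.

First, if $Y=O(\sigma)$, there is $GY=O(\sigma)$, unique modulo $O(\sigma^n)$, with $\Delta GY=Y+O(\sigma^n)$. If $Y=O(\sigma^k)$ with $k<n$, then $GY=-Y/k(n-k)+O(\sigma^{k+1})$.

Second, every function or tractor along $\Sigma$ has a \emph{harmonic extension} $V$, meaning $\Delta V=O(\sigma^n)$. It is unique modulo $O(\sigma^n)$, and equals $\tilde V-G\Delta\tilde V$ for any smooth extension $\tilde V$.

Third, Lemma~\ref{reslem} and \eqref{yform} give $\Res(\sigma^{k+1}yT)=k(n-k)\Res(\sigma^kT)$. Hence, as in \cite{GWvol}, a function $h=O(\sigma)$ satisfies
\begin{equation}\label{pointwise}
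\Res h=\frac1{(n-1)!^2}\int_\Sigma y^{n-1}(\sigma^{-1}h).
\end{equation}

Now set
\[
E=\Rho+\tfrac12g^o,\qquad e=|E|^2 .
\]
By \eqref{unit} and the Bianchi identity, $\tr E=-\frac{n+1}2\sigma^{n+1}B$ and $\dv E=d\tr E$. As an endomorphism, $E$ has the same trace-free part as $\sigma\nabla^g\nabla^g\sigma+\sigma^2\Rho^g$. Its leading term is therefore $\sigma\mathring{\II}$ \cite[Section 3.1]{GW}. With $\nu=d\sigma/\sigma$ this gives
\begin{equation}\label{Eorder}
E=O_1,\qquad E(\nu,\cdot)=O_2 .
\end{equation}
From \eqref{conn}, $\nabla I=(0,E,0)+O_{n+1}$ and $\Delta I=-eX+O(\sigma^n)$.

\begin{proposition}\label{dirichlet}
Put $\cD=-\cW/(n-1)!^2$. For every smooth extension $\tilde V$ of $N$,
\begin{equation}\label{Dgen}
\cD=\Res|\nabla\tilde V|^2+\Res\langle G\Delta\tilde V,\Delta\tilde V\rangle .
\end{equation}
In particular $\cD=\Res e+\cR$, where $\cR=\Res\langle G(eX),eX\rangle$.
\end{proposition}

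\begin{proof}
Let $V$ be the harmonic extension of $N$, and write $\Delta V=\sigma^nT$. By \eqref{yform}, $yV=I^{-2}\sigma^{n-1}T$ and $y(\sigma^jT)=j(n-j)\sigma^{j-1}T+O(\sigma^j)$. So $\Pop_nN=(n-1)!^2\,T|_\Sigma$, and
\[
\cD=-\Res\langle V,\Delta V\rangle=\Res|\nabla V|^2 .
\]
Substituting $V=\tilde V-G\Delta\tilde V$ and integrating by parts gives \eqref{Dgen}. The last statement is the case $\tilde V=I$.
\end{proof}

\subsection{Variations}

Let $s_k$ be the $k$th elementary symmetric function of $E$, with $s_0=1$ and $s_{-1}=0$.

\begin{lemma}
Let $\Sigma$ move with normal speed $f$. If $k\leq2$, or if $M$ is conformally flat, then
\begin{equation}\label{vars}
\delta\Res s_k=\Res\big(\omega\,[(n+1-2k)s_k+(n+2-k)s_{k-1}]\big).
\end{equation}
In every background,
\begin{equation}\label{vare}
\delta\Res e=n(n+1)\int_\Sigma f\cB+(n-3)\Res(\omega e).
\end{equation}
\end{lemma}

\begin{proof}
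Since $\delta g^o=2\omega g^o$, the endomorphism $E$ varies by $-\nabla^2\omega-2\omega E+\omega$. Hence
\[
\dot s_k=-T_{k-1}\cdot\nabla^2\omega-2k\omega s_k+(n+2-k)\omega s_{k-1},
\]
where $T_{k-1}$ is the Newton tensor of $E$. This tensor is divergence free if $k\leq2$. It is divergence free for all $k$ if $E$ is a Codazzi tensor, as it is in the conformally flat case \cite{Via}. Lemma~\ref{reslem} now gives \eqref{vars}.

Next, $\sigma\omega=f$ along $\Sigma$, so $\Res(\omega s_1)=-\frac{n+1}2\int f\cB$. As $e=s_1^2-2s_2$, the case $k=2$ of \eqref{vars} is \eqref{vare}.
\end{proof}

Since $\Res s_1=0$, the cases $k=0,1$ also recover \eqref{gradA}.

\section{Integrated conformal hypersurface invariants}\label{dec}

\subsection{A canonical Poincar\'e--Einstein approximation}

Let $r$ be a defining function. Consider metrics $\gamma=r^{-2}\tilde\gamma$, where $\tilde\gamma$ is a smooth metric near $\Sigma$ with $|dr|_{\tilde\gamma}=1$ along $\Sigma$. Put $Z=\Ric^\gamma+n\gamma$ and $S=\tr_\gamma Z$. The conformal transformation law of the Ricci tensor reads
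\begin{equation}\label{Z}
r^2Z=r^2\Ric^{\tilde\gamma}+(n-1)\,r\,\tilde\nabla^2r+\big(r\tilde\Delta r+n(1-|dr|^2_{\tilde\gamma})\big)\tilde\gamma .
\end{equation}
Thus $Z=O_1$, and changing $\gamma$ by $O_j$ with $j\geq1$ changes $Z$ and $S$ by $O_j$.

The Einstein equation is usually solved order by order after fixing a gauge \cite{FG,GL}. We need the fact that no gauge is required. Define
\[
\Phi_k(\gamma)=\Big(1-\frac{S}{n(k+1)(n+1-k)}\Big)\gamma,\qquad
\Psi_k(\gamma)=\gamma-\frac{2Z}{k(n-k)} .
\]

\begin{lemma}\label{flow}
Suppose that $Z=O_k$.
\begin{enumerate}
\item[(i)] If $1\leq k\leq n$, then $\Phi_k(\gamma)$ has $Z=O_k$ and $S=O_{k+1}$.
\item[(ii)] If $1\leq k\leq n-1$ and $S=O_{k+1}$, then $\Psi_k(\gamma)$ has $Z=O_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Multiply $\gamma$ by $1+h$ with $h=O_k$. Then $Z$ remains $O_k$, and modulo $O_{k+1}$ the function $S$ changes by
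\[
-n\Delta^\gamma h+n(n+1)h=n(k+1)(n+1-k)h .
\]

(ii) Write $Z=r^{k-2}\tau$ with $\tau$ smooth. By hypothesis $\tau$ is trace-free along $\Sigma$. In smooth coordinates,
\[
\dv_\gamma Z=r^{k-1}\big[(k-n-1)\,\tau(\tilde\nabla r,\cdot)+(\tr_{\tilde\gamma}\tau)\,dr\big]+O(r^k).
\]
The Bianchi identity gives $\dv_\gamma Z=\frac12dS=O(r^k)$. So $\tau$ is also tangential along $\Sigma$.

Now add $r^kb$ to $\tilde\gamma$, where $b$ is tangential and trace-free along $\Sigma$. Modulo $O(r^{k+1})$, the three terms on the right of \eqref{Z} change by
\[
-\tfrac12k(k-1)r^kb,\qquad \tfrac12k(n-1)r^kb,\qquad 0 .
\]
Their sum is $\frac12k(n-k)r^kb$. The choice $b=-2\tau/k(n-k)$ cancels $r^k\tau$.
\end{proof}

We apply these maps to the singular Yamabe metric and set
\begin{equation}\label{ghat}
\hat g=\Phi_n\circ\Psi_{n-1}\circ\Phi_{n-1}\circ\cdots\circ\Psi_1\circ\Phi_1\,(g^o).
\end{equation}
This metric is defined near $\Sigma$ and depends only on $g^o$. It satisfies
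\[
\hat g-g^o=O_1,\qquad Z(\hat g)=O_n,\qquad S(\hat g)=O_{n+1}.
\]
The freedom in $\sigma$ changes $g^o$, and hence $\hat g$, only by $O_{n+1}$.

By \cite[Section 5]{GL}, there are a defining function $\rho$ and a collar of $\Sigma$ in which
\[
\hat g=\rho^{-2}(d\rho^2+h_\rho),\qquad h_0=\bar g .
\]
Write $h_{(k)}$ for the Taylor coefficients of $h_\rho$. The next lemma is due to Fefferman and Graham \cite{FG}.

\begin{lemma}\label{FGlem}
The tensors $h_{(1)},\dots,h_{(n-1)}$ and the function $\tr_{\bar g}h_{(n)}$ are determined by $\bar g$.
\end{lemma}

\begin{proof}
Suppose that two such expansions first differ by $\rho^kb$. By \eqref{Z}, the tangential parts of $\rho^2Z$ differ at order $\rho^k$ by $\frac k2\big((n-k)b+(\tr b)\bar g\big)$. The functions $S$ differ at that order by $k(n+1-k)\tr b$. So $b=0$ if $k<n$, and $\tr b=0$ if $k=n$.
\end{proof}

\subsection{The decomposition}

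In geodesic normal coordinates any ambient metric takes the form $dr^2+h_r$. The Taylor coefficients $h_{(k)}$, $k\geq1$, may be arbitrary symmetric tensors on $\Sigma$. The natural scalars of weight $-n$ are then the linear combinations of complete contractions of the tensors $\bar\nabla^j\bar R$ and $\bar\nabla^jh_{(k)}$ of total order $n$, where these factors have orders $j+2$ and $j+k$. Such a scalar depends only on the $n$-jet of $g$ along $\Sigma$. It involves $h_{(n)}$ only through its trace.

We use Alexakis' theorem \cite{Alex} in the following form. Let $n$ be even, and let $F_0$ be a linear combination of complete contractions of the tensors $\bar\nabla^j\bar R$, of weight $-n$. If its integral over closed $n$-manifolds is conformally invariant, then $F_0$ is the sum of a multiple of the Pfaffian, a pointwise conformal invariant of $\bar g$, and the divergence of a natural vector field.

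\begin{proof}[Proof of Theorem~\ref{decomp}]
Write $\cF(g)=\int_\Sigma F$, and put
\[
\kappa=\sigma^2(\hat g-g^o),\qquad g_t=g+t\kappa\quad(0\leq t\leq1).
\]
The tensor $\kappa$ is smooth and vanishes along $\Sigma$. So each $g_t$ is a metric near $\Sigma$, and $g_1=\sigma^2\hat g$. For $f\in C^\infty(\Sigma)$, let $\tilde f$ be its harmonic extension with respect to $g^o$, and define
\[
\ell(f)=\int_0^1\frac{d}{ds}\Big|_{s=0}\cF\big(g_t+s\tilde f\kappa\big)\,dt .
\]

\emph{Step 1: $\ell$ is represented by a pointwise invariant.} The function $\tilde f$ is determined modulo $O(\sigma^n)$. The tensor $\kappa$ is $O(\sigma)$ and is determined modulo $O(\sigma^{n+1})$. Hence the $n$-jet of $g_t+s\tilde f\kappa$ along $\Sigma$ involves no choices, and $\ell$ is well defined.

The required Taylor coefficients of $\sigma$, $\hat g$ and $\tilde f$ come from finite recursions that divide only by nonzero constants. All the compactified metrics involved equal $g$ along $\Sigma$, so inverting them introduces no new denominators. Therefore $\ell(f)=\int_\Sigma\mathsf Lf$ for a natural linear differential operator $\mathsf L$ of weight $-n$. Integration by parts gives
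\[
\ell(f)=\int_\Sigma f\,\cI'
\]
for a natural scalar $\cI'$ of weight $-n$.

Replace $g$ by $\Omega^2g$. Then $\sigma$ becomes $\Omega\sigma$, while $g^o$, $\hat g$ and $\tilde f$ do not change. The metric $g_t+s\tilde f\kappa$ is thus multiplied by $\Omega^2$. Since $\cF$ is conformally invariant, $\ell(f)$ is unchanged. This holds for every $f$, so $\cI'$ is a pointwise conformal invariant.

\emph{Step 2: the integral of $F+\cI'$ is intrinsic.} The harmonic extension of $1$ is $1$. So $\ell(1)=\cF(g_1)-\cF(g)$, that is,
\[
\int_\Sigma(F+\cI')=\cF(g_1)=\cF(\rho^2\hat g).
\]
By Lemma~\ref{FGlem}, the right side depends only on $(\Sigma,\bar g)$.

\emph{Step 3: reduction to an intrinsic scalar.} Write $F+\cI'=\sum_{m\geq0}F_m$, where $F_m$ is homogeneous of degree $m$ in the tensors $h_{(k)}$, $k\geq1$, of $g$. These tensors are arbitrary, so Step 2 gives $\int_\Sigma F_m=0$ for $m\geq1$.

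Differentiate such an $F_m$ in the direction of arbitrary symmetric tensors $b_k$, and integrate by parts. The result is $\sum_k\langle b_k,C_k\rangle$, with $C_k$ symmetric and natural, plus the divergence of a natural expression linear in the $b_k$. Its integral always vanishes, so each $C_k$ is zero. Taking $b_k=h_{(k)}$ exhibits $mF_m$ as a natural divergence.

The remaining term $F_0$ is intrinsic. Its integral equals $\cF(g)+\int\cI'$ and so is conformally invariant. If $n$ is odd, then $F_0=0$, because complete contractions of the $\bar\nabla^j\bar R$ have even order. If $n$ is even, we apply Alexakis' theorem to $F_0$. In both cases $F=F_0-\cI'+\sum_{m\geq1}F_m$ has the stated form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
Apply Theorem~\ref{decomp} to the natural scalar whose integral is $\cA$. Then use the Chern--Gauss--Bonnet theorem and \eqref{gradA}.
\end{proof}

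\subsection{Holographic formulas for the energy}\label{holo}

For the anomaly, the metric \eqref{ghat} gives a closed formula.

\begin{proposition}\label{explicit}
Let $\Theta=1-dv^{\hat g}/dv^{g^o}$. Then $y^{n-1}(\sigma^{-1}\Theta)|_\Sigma$ is a pointwise conformal invariant, and
\[
\cA=\frac1{(n-1)!^2}\int_\Sigma y^{n-1}(\sigma^{-1}\Theta)+\cA_0(\Sigma,\bar g).
\]
Here $\cA_0$ is the Poincar\'e--Einstein volume anomaly of $(\Sigma,\bar g)$. It vanishes for odd $n$, and is a universal multiple of the total Branson $Q$-curvature for even $n$.
\end{proposition}

\begin{proof}
The function $\Theta$ is $O(\sigma)$, depends only on $g^o$, and is determined modulo $O(\sigma^{n+1})$. This gives the first claim.

The difference $\cA-\Res\Theta$ is the logarithmic coefficient in the volume expansion of $\hat g$. Computed with the cutoff $\rho$, it is the integral of the $\rho^n$ coefficient of $(\det h_\rho/\det h_0)^{1/2}$. By Lemma~\ref{FGlem} this is $\cA_0$, whose value is given in \cite{GZ}. Now use \eqref{pointwise}.
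\end{proof}

In a conformally flat background there is a simpler solution in both parities. Define $a_0=1$ and $a_{k+1}=-\frac{n+1-2k}{n+1-k}\,a_k$ for $0\leq k\leq n$.

\begin{proposition}
If $M$ is conformally flat, the integral of the pointwise invariant
\[
-\frac1{(n-1)!^2}\;y^{n-1}\Big(\sigma^{-1}\sum_{k=2}^na_ks_k\Big)\Big|_\Sigma
\]
has gradient $\frac12(n^2-1)\cB$.
\end{proposition}

\begin{proof}
By \eqref{vars}, the variation of $\sum_{k=0}^{n+1}a_k\Res s_k$ telescopes to a multiple of $\Res(\omega\det E)$. This vanishes, since $\det E=O(\sigma^{n+2})$ by \eqref{Eorder}. Also $\Res s_0=\cA$ and $\Res s_1=\Res s_{n+1}=0$. Apply \eqref{gradA} and \eqref{pointwise}.
\end{proof}

For odd $n$ this reflects the Chern--Gauss--Bonnet theorem for $g^o$, studied for $n=3$ by Graham and Gursky \cite{GG}.

\section{The leading term of the gradient}\label{lead}

\begin{proof}[Proof of Theorem~\ref{compare}(i)]
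The statement is local, so we may work on $T^n\times\R$ with flat metric $dx^2+dz^2$. Let $\Sigma_\eps=\{z=\eps u(x)\}$, and write $\sigma=z-\eps\varphi+O(\eps^2)$ with $\varphi|_{z=0}=u$. To first order, \eqref{unit} reads
\begin{equation}\label{lin}
z\Delta^g\varphi-(n+1)\partial_z\varphi=\tfrac{n+1}2\,z^{n+1}B^{(1)} ,
\end{equation}
where $B^{(j)}$ is the $\eps^j$ coefficient of $B$. Hence, modulo $O(z^{n+2})$,
\begin{equation}\label{phi}
\varphi=\sum_jb_jz^{2j}\Delta_x^ju,\qquad b_j=\prod_{i=1}^j\frac1{2i(n+2-2i)} ,
\end{equation}
where the sum is over $2j<n+2$.

We test gradients against the variation $z=\eps u+tv$ at $t=0$. For this variation $f\,dv^{\bar g}=v\,dx$. At $\eps=t=0$ we have $E=0$, so $e$ vanishes to second order in $(\eps,t)$ and $\cR$ to fourth order. Proposition~\ref{dirichlet} and \eqref{vare} give
\begin{equation}\label{dD}
\int v\grad\cD\,dx=n(n+1)\int v\,\cB\,dx+(n-3)\Res(\omega e)+O(\eps^3).
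\end{equation}

If $n$ is even, \eqref{lin} gives
\begin{equation}\label{Beven}
\cB^{(1)}(u)=\tfrac2{n+1}\,b_{n/2}\,\Delta_x^{n/2+1}u .
\end{equation}
Since $e=O(\eps^2)$, the claim follows from \eqref{dD}.

Let $n$ be odd. Then every $b_j$ is finite, and we may take $\varphi$ to have the full Taylor series \eqref{phi}. With this choice $B^{(1)}$ vanishes to infinite order at $z=0$. Let $\psi$ be the corresponding function for $v$, and put $\zeta=\varphi/z$ and $\eta=\psi/z$. Then $\omega=\eta+O(\eps)$.

For the rest of the proof $\nabla$, $\Delta$ and $\Res$ refer to the hyperbolic metric $z^{-2}g$, and we ignore terms vanishing to infinite order. Equation \eqref{lin} becomes $\Delta\zeta=(n+1)\zeta$, and likewise for $\eta$. Put $C=\Res(\eta\zeta^2)$. We reduce all cubic terms to $C$ by integration by parts, a device familiar from three-point couplings in the AdS/CFT correspondence. The product rule and Bochner's formula give
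\[
|\nabla\zeta|^2=\tfrac12\Delta\zeta^2-(n+1)\zeta^2,\qquad
|\nabla^2\zeta|^2=\tfrac12\Delta|\nabla\zeta|^2-|\nabla\zeta|^2 .
\]
Therefore
\[
\Res(\eta|\nabla\zeta|^2)=-\tfrac{n+1}2\,C,\qquad \Res(\eta|\nabla^2\zeta|^2)=-\tfrac{n^2-1}4\,C .
\]
Now $E=\eps(\zeta-\nabla^2\zeta)+O(\eps^2)$, so $e=\eps^2\big(|\nabla^2\zeta|^2-(n+1)\zeta^2\big)+O(\eps^3)$. Thus the residue in \eqref{dD} equals
\begin{equation}\label{we}
-\tfrac14(n+1)(n+3)\,C\,\eps^2+O(\eps^3).
\end{equation}

Next write $s=\sigma/z=1-\eps\zeta+\eps^2\zeta_2+O(\eps^3)$. In the hyperbolic scale, $I^2=|\nabla s|^2-\frac2{n+1}s\Delta s+s^2$. The $\eps^2$ coefficient of \eqref{unit} is therefore
\[
|\nabla\zeta|^2-\zeta^2-\tfrac2{n+1}(\Delta-n-1)\zeta_2=z^{n+1}B^{(2)} .
\]
Multiply by $\eta$ and take the residue. The term in $\zeta_2$ drops out, leaving
\[
\int v\,\cB^{(2)}(u)\,dx=-\tfrac{n+3}2\,C .
\]
By \eqref{dD} and \eqref{we}, the $\eps^2$ coefficient of $\grad\cD$ is $\cB^{(2)}$ multiplied by
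\[
n(n+1)+\tfrac12(n-3)(n+1)=\tfrac32(n^2-1).
\]

Finally, $C$ is the integral of the $z^{n+3}$ coefficient of $\psi\varphi^2$. Hence
\begin{equation}\label{Bodd}
\cB^{(2)}(u)=-\frac{n+3}2\sum_{i+j+k=\frac{n+3}2}b_ib_jb_k\,\Delta_x^i\big(\Delta_x^ju\,\Delta_x^ku\big).
\end{equation}
The symbol of the associated symmetric bilinear operator is a nonzero polynomial in $|\xi+\xi'|^2$, $|\xi|^2$ and $|\xi'|^2$. For $n\geq2$ these three quantities fill an open set. So $\cB^{(2)}\neq0$.
\end{proof}

\begin{remark}
Conformally invariant bidifferential operators of the shape \eqref{Bodd} go back to Ovsienko and Redou \cite{OR}. For $n=3$ and $u=x_1^3/6$, formula \eqref{Bodd} gives $2/9$. This agrees with the formula for $\cB$ in \cite[Section 2.3]{GW}.
\end{remark}

\section{Beyond leading order}\label{beyond}

To prove Theorem~\ref{compare}(ii) we need to control the remainder $\cR$. Let $n\geq4$. For $2\leq k\leq n-2$ we have $k(n-k)>n-1$. So there is a function $\vartheta=O(\sigma^2)$ with
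\begin{equation}\label{theta}
(-\Delta)(n+1-\Delta)(1-n-\Delta)\vartheta=e+O(\sigma^{n-1}).
\end{equation}
Put
\[
w=-\Delta\vartheta,\qquad a=(n-3)w+(n^2-1)\vartheta,
\]
\[
Y=\big(0,\ 2(n^2-1)E\nabla\vartheta,\ 4E\cdot\nabla^2w-ea\big).
\]
The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{rem}
The terms $E\nabla\vartheta$, $E\cdot\nabla^2w$ and $ea$ are $O_4$, and
\[
\cR=\Res\Big(ea-4\big(a+(n^2-1)\vartheta\big)E\cdot\nabla^2w+ea^2+\langle GY,Y\rangle\Big).
\]
\end{lemma}

\subsection{Plane waves}

\begin{proof}[Proof of Theorem~\ref{compare}(ii) for $n\neq5$]
Suppose that $\grad\cD=\lambda\cB$ in Euclidean space. At a point of a graph where $du=0$, both sides are universal linear combinations of complete contractions of derivatives of $u$. A polynomial identity for real jets also holds for complex jets. So the identity holds for hypersurfaces with spacelike normal in any flat Lorentzian manifold. Section~\ref{res} and Lemma~\ref{rem} do not depend on the signature of $\bar g$.

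On $T^n\times\R$, with a parameter $\beta$, take the flat metric
\[
g=dz^2+2\,ds\,dt+\beta z\,ds^2+dx_3^2+\dots+dx_n^2 .
\]
For $\Sigma=\{z=0\}$, the function $\sigma=z$ solves $I^2=1$ exactly. We have $\nabla^g\nabla^gz=\frac\beta2ds^2$, so $e=0$ and $E\cdot\nabla^2=\frac\beta2z^3\partial_t^2$. On functions of $z$ multiplied by $\cos(s-t)$,
\begin{equation}\label{ops}
\begin{gathered}
\Delta^g=\partial_z^2+2+\beta z,\qquad E\cdot\nabla^2=-\tfrac\beta2z^3,\\
\Delta z^k=-k(n-k)z^k+2z^{k+2}+\beta z^{k+3}.
\end{gathered}
\end{equation}

Move $\Sigma$ to $\{z=\eps\cos(s-t)\}$. A subscript $1$ will denote the coefficient of $\eps\cos(s-t)$. Write $\sigma_1=-\varphi$, with $\varphi=\sum\varphi^{(k)}z^k$ and $\varphi^{(0)}=1$. Equation \eqref{lin} applies here too, and gives
\[
k(n+2-k)\varphi^{(k)}=2\varphi^{(k-2)}+\beta\varphi^{(k-3)}\qquad(1\leq k\leq n+1),
\]
\[
\cB_1=\tfrac2{n+1}L,\qquad L(\beta):=2\varphi^{(n)}+\beta\varphi^{(n-1)} .
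\]
So $L=\sum L_j\beta^j$ is a sum over paths from $0$ to $n+2$ with steps of length two and three. These steps have weights $2$ and $\beta$, and each intermediate point $k$ has weight $1/k(n+2-k)$. In particular $L_j>0$ whenever $n+2-3j$ is even and nonnegative.

The weights are symmetric under reversal of paths. Cutting a path at a marked step of length three therefore gives
\[
L'(\beta)=\sum_{k+l=n-1}\varphi^{(k)}\varphi^{(l)} .
\]
From $e=\sigma^2|(\nabla^g\nabla^g\sigma)_\circ|_g^2+O(\sigma^{2n+2})$ we find $e_1=\beta z^2\varphi$ to the order needed. Let $m=\int_{T^n}\cos^2(s-t)$. Since $\omega=z^{-1}\varphi\cos(s-t)+O(\eps)$, equation \eqref{vare} becomes
\begin{equation}\label{wavee}
\tfrac d{d\eps}\Res e=\eps m\big(2nL+(n-3)\beta L'\big)+O(\eps^2).
\end{equation}

We turn to $\cR$. At $\eps=0$ we take $\vartheta=0$. Consider the three factors in \eqref{theta}, acting on the span of $z^2,\dots,z^{n-2}$ modulo $z^{n-1}$. By \eqref{ops} each is triangular, with positive constants on the diagonal. Its other entries are $0$, $-2$ or $-\beta$. So the three inverses preserve polynomials in $(z,\beta)$ with nonnegative coefficients. Modulo $z^{n-1}$, each of $e_1$, $\vartheta_1$, $w_1$ and $a_1$ is therefore $\beta z^2$ times such a polynomial.

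The term $ea^2$ in Lemma~\ref{rem} is $O(\eps^3)$. The tractor $Y$ vanishes at $\eps=0$, and its first order term is $O(\beta^2)$. Hence $\cR=\eps^2mR(\beta)+O(\eps^3)$, where modulo $O(\beta^4)$ the function $R$ is the $z^n$ coefficient of
\[
e_1a_1+2\beta z^3\big(a_1+(n^2-1)\vartheta_1\big)w_1 .
\]
This coefficient involves the factors only modulo $z^{n-1}$. So the Taylor coefficients of $R$ satisfy $R_0=R_1=0$ and $R_2,R_3\geq0$.

By \eqref{wavee}, the assumed identity implies
\[
\Big(2n-\frac{2\lambda}{n+1}+(n-3)j\Big)L_j+2R_j=0\qquad(0\leq j\leq3).
\]
If $n$ is even, the bracket vanishes for $j=0$. It is then positive for $j=2$, and $L_2>0$ because $n\geq4$. If $n\geq7$ is odd, the bracket vanishes for $j=1$. It is then positive for $j=3$, and $L_3>0$. In both cases we have a contradiction.
\end{proof}

\subsection{Cylinders}

Let $\Sigma=S^m\times\R^{n-m}\subset\R^{n+1}$ with $1\leq m<n$, where the sphere has radius $1/n$. We divide by a lattice to make $\Sigma$ closed. The energy of such a cylinder is proportional to the radius raised to the power $m-n$. So for both $\cA$ and $\cD$, the gradient along the inward normal is $n(n-m)$ times the energy per unit area.

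Let $r$ be the inward distance from $\Sigma$. Put $\rho=1-nr$ and $x=\sigma/\rho$, and regard
\[
p=\frac{d\sigma}{dr}=1-\sum_{k\geq1}\pi_kx^k,\qquad q=\tfrac12(1-p^2)
\]
as functions of $x$. Since $\sigma\partial_r=x(p+nx)\partial_x$, we find
\[
I^2-1=-\tfrac2{n+1}\big[(n+1-x\partial_x)q-nx(mp-x\partial_xp)\big].
\]
Hence $\pi_1=m$ and
\begin{equation}\label{rec}
\pi_k=\frac{n(k-1-m)}{n+1-k}\,\pi_{k-1}+\frac12\sum_{i=1}^{k-1}\pi_i\pi_{k-i}\qquad(2\leq k\leq n).
\end{equation}
Moreover $\cB=\frac2{n+1}n(n-m)\pi_n$. By \eqref{gradA}, the value of $\cA$ per unit area is $(n-1)\pi_n$.

\begin{proof}[Proof of Theorem~\ref{compare}(ii) for $n=5$]
When $n=5$, the first term of \eqref{ID} vanishes at weight $-2$. By \eqref{yform}, $(\Delta+6)h=O(\sigma^4)$ for every $h=O(\sigma^2)$. So we may take $\vartheta=e/144$, and then $a=e/4+O(\sigma^4)$. All terms in Lemma~\ref{rem} except the first are $O(\sigma^6)$. Thus
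\[
\cD=\Res\big(e+\tfrac14e^2\big).
\]

Take $m=1$. Equation \eqref{rec} gives $(\pi_1,\dots,\pi_5)=(1,\frac12,\frac43,\frac{65}8,\frac{392}3)$. So $3\cA=1568$ per unit area, and $q=x+\frac56x^3+\frac{20}3x^4+O(x^5)$. Using $d\log\rho/dx=-5/(p+5x)$, we obtain
\[
dv^{g^o}=\frac{\rho^{-4}\,dx\,dv^{\bar g}}{x^6(p+5x)}
=x^{-6}\Big(1+16x+\tfrac{193}2x^2+\tfrac{800}3x^3+\cdots\Big)dx\,dv^{\bar g}.
\]
Modulo $O(x^6)$, the eigenvalues of $E$ are $q$ (four times), $q-5px$ and $-5(q-px)$. Hence
\[
e=20x^2-40x^3+30x^4+\tfrac{140}3x^5+O(x^6).
\]
Per unit area, $\Res e=2000$ and $\Res e^2=4800$, so $\cD=3200$.

If $\grad\cD$ were a multiple of $\cB$, part (i) and \eqref{gradA} would force $\grad\cD=3\grad\cA$. On the cylinder this would give $3200=1568$.
\end{proof}

\begin{remark}
For $n=4$, Lemma~\ref{rem} gives $\cR=\frac{19}{36}\int_\Sigma|\mathring{\II}|^4$. On the cylinder with $m=1$ one then finds $\cD=134+76=210$ per unit area. The formula for the extrinsic Paneitz operator in \cite{Juhl} yields the same number.
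\end{remark}

The recursion \eqref{rec} also settles the question of positivity. Graham and Reichert \cite{GR} used products of spheres in a similar way for their four-dimensional energy.

\begin{proposition}\label{unbounded}
For $n\geq3$, the functionals $\cA$ and $\int_\Sigma\cI_n$ are unbounded above and below on closed hypersurfaces of $\R^{n+1}$.
\end{proposition}

\begin{proof}
For $m=1$, \eqref{rec} shows that every $\pi_k$ is positive. For $m=2$ put $\theta_k=-\pi_k$. Then $\theta_2=2/(n-1)$, and for $3\leq k\leq n$
\[
\theta_k=d_k\theta_{k-1}-\frac12\sum_{i=2}^{k-2}\theta_i\theta_{k-i},\qquad d_k=2+\frac{n(k-3)}{n+1-k}.
\]
Here $d_3=2$ and $d_{k+1}\geq d_k+1$.

We claim that $d_k-1\leq\theta_k/\theta_{k-1}\leq d_k$. This is clear for $k=3$. If it holds below $k$, the earlier ratios are positive and nondecreasing. Each of the $k-3$ products in the sum is then at most
\[
\theta_2\theta_{k-2}\leq\frac{\theta_2\theta_{k-1}}{k-3}.
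\]
So the subtracted term lies between $0$ and $\theta_{k-1}/(n-1)$, which proves the claim. Hence $\pi_n<0$ for $m=2$.

Now take the tube of radius $\eps$ around a round $S^{n-m}\subset\R^{n+1}$, with the inward normal, and rescale it to have radius $1/n$. As $\eps\to0$, its local geometry converges uniformly to that of the cylinder, and its area tends to infinity. So $\cA\to+\infty$ for $m=1$ and $\cA\to-\infty$ for $m=2$. The Euler characteristic is constant along each family.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{rem}}\label{app}

If $h=O(\sigma^2)$, then $\nabla h=2h\nu+O_3$. Modulo $O_3$, the Hessian $\nabla^2h$ is a combination of $h\,\nu\otimes\nu$ and $h\,g^o$. The order statements now follow from \eqref{Eorder}. In particular $Y=O(\sigma^3)$ as a tractor.

We compute in the scale $g^o$ modulo $O_{n+1}$. We may then treat $E$ as trace-free and divergence free, and use $\Ric=(n-1)E-ng^o$. For $U=(a,\mu,c+\frac12a)$, two applications of \eqref{conn} give
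\[
\Delta U=
\begin{pmatrix}
t\\[1mm]
\Delta\mu+\mu+2\nabla c+2E(\nabla a-\mu)\\[1mm]
\frac12t+(\Delta+n+1)c+2\dv\mu-2E\cdot\nabla\mu-ea
\end{pmatrix},
\]
where $t=\Delta a-2\dv\mu-(n+1)c$.

Take $a$ as in the lemma, $\mu=-2\nabla w$ and $c=(\Delta-n+1)w$. Since $\Delta a=(n-3)\Delta w-(n^2-1)w$, we get $t=0$. Using $\Delta\nabla w=\nabla\Delta w+\Ric(\nabla w)$, the middle slot becomes
\[
2E\nabla\big(a-(n-3)w\big)=2(n^2-1)E\nabla\vartheta .
\]
The bottom slot is
\[
(\Delta-n-1)(\Delta+n-1)w+4E\cdot\nabla^2w-ea .
\]
By \eqref{theta}, therefore,
\[
\Delta U=eX+Y+Y_0,\qquad Y_0=hX+O(\sigma^n),
\]
for a function $h=O(\sigma^{n-1})$.

The components of $U$ are $O_2$, so $U=O(\sigma)$ and $\tilde V=I+U$ extends $N$. We have $\Delta\tilde V=Y+Y_0+O(\sigma^n)$. The tractor $Y_0$ is $O(\sigma^{n-2})$, and its leading term is a multiple of the null tractor $\sigma X$. Hence $\langle GY_0,Y_0\rangle=O(\sigma^{2n-3})$. The pairings $\langle GY,Y_0\rangle$, $\langle GY_0,Y\rangle$ and $\langle U,Y_0\rangle$ are $O(\sigma^{n+1})$. Since $n\geq4$, none of these has a residue.

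Now $\langle U,X\rangle=a$, so \eqref{Dgen} gives
\begin{align*}
\cD&=\Res\big(e-2\langle U,\Delta I\rangle-\langle U,\Delta U\rangle+\langle GY,Y\rangle\big)\\
&=\Res\big(e+ea-\langle U,Y\rangle+\langle GY,Y\rangle\big).
\end{align*}
Finally,
\[
\langle U,Y\rangle=4a\,E\cdot\nabla^2w-ea^2-4(n^2-1)E(\nabla w,\nabla\vartheta),
\]
and integration by parts gives $\Res E(\nabla w,\nabla\vartheta)=-\Res(\vartheta\,E\cdot\nabla^2w)$. This proves the lemma.\qed

\end{document}
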